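\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\T}{\mathbb T}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\II}{\mathcal I}
\newcommand{\WW}{\mathcal W}
\newcommand{\id}{\mathrm{id}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\err}{\operatorname{err}}

\begin{document}

\title{Non-removability of Degenerate Limit Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the limit set of a finitely generated, geometrically infinite Kleinian group is never conformally removable. The same argument shows that the Apollonian gasket and the locally connected Julia sets of quadratic Siegel polynomials are not removable.
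\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact subset $K$ of the Riemann sphere $\Ch$ is {\it (conformally) removable} if every homeomorphism of $\Ch$ that is conformal off $K$ is a M\"obius transformation. Removability says that the conformal structure of the sphere is determined by that of $\Ch\setminus K$, together with the topological pattern in which the complement is glued along $K$. It is the usual source of uniqueness in problems of welding and mating. Quasicircles are removable and sets of positive area are not. A compact set containing a non-removable set is itself non-removable.

\smallskip

\noindent {\bf Motivation and Statement of Results:}\\
Let $\Gamma$ be a finitely generated, geometrically infinite Kleinian group whose limit set $\Lambda_\Gamma$ is not the whole sphere. Then $\Lambda_\Gamma$ has Hausdorff dimension two \cite{BJ} and area zero \cite{Ag,CG,Ca}, so its size does not decide the following.

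\begin{qn}\label{q1}
Can $\Lambda_\Gamma$ be removable? In particular, is the limit set of a simply degenerate surface group removable?
\end{qn}

Ntalampekos \cite{Nt1} proved that the Sierpi\'nski gasket is not removable. His proof uses the Euclidean geometry of the complementary triangles, and it left open the case of other gaskets. The best known of these is a limit set.

\begin{qn}\label{q2}
Is the Apollonian gasket removable? Is any image of the Sierpi\'nski gasket under a homeomorphism of $\Ch$ removable?
\end{qn}

On the other side of Sullivan's dictionary there is a parallel question.

\begin{qn}\label{q3}
Is every quadratic Julia set of area zero removable? Is the Julia set of the golden mean Siegel polynomial removable?
\end{qn}

To our knowledge all three questions were open. We answer them in the negative.

\smallskip

\noindent {\bf Theorem \ref{main}:} {\it The limit set of a finitely generated, geometrically infinite Kleinian group is not removable.}

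\smallskip

\noindent {\bf Theorem \ref{gasket}:} {\it The Apollonian gasket is not removable. Neither is the image of the Apollonian or the Sierpi\'nski gasket under any homeomorphism of $\Ch$.}

\smallskip

\noindent {\bf Theorem \ref{siegel}:} {\it If a quadratic polynomial has a Siegel fixed point and its Julia set is locally connected, then the Julia set is not removable.}

\smallskip

Theorem \ref{siegel} applies to $e^{2\pi i\theta}z+z^2$ for almost every $\theta$, and these Julia sets have area zero \cite{PZ}. It also applies to every $\theta$ of bounded type \cite{Pe}, for which the Hausdorff dimension is less than two \cite{Mc2}.

All three results come from one criterion, Theorem \ref{criterion}. It says that a locally connected continuum is non-removable if its complementary domains are glued to themselves and to each other only along sets of prime ends of logarithmic capacity zero. No metric regularity is assumed. The criterion applies to limit sets because of Mj's theorem \cite{Mj1} that Cannon-Thurston maps exist and connected limit sets are locally connected.

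\smallskip

\noindent {\bf Relationship with the Ending Lamination Theorem:}\\
For a simply degenerate surface group without accidental parabolics, the Cannon-Thurston map is the boundary value of the Riemann map of the domain of discontinuity. It glues the circle to itself along the ending lamination \cite{Mj1,Mj2}. By the Ending Lamination Theorem \cite{BCM}, this gluing and the Fuchsian group acting on the disk determine the Kleinian group. One might hope that the gluing alone determines the limit set, as the welding of a quasicircle does. Corollary \ref{flexible} shows that, once equivariance is dropped, the solutions of the gluing problem are dense among all univalent maps of the disk.

\smallskip

\noindent {\bf History:}\\
Removability was proved
\begin{enumerate}
\item by Jones \cite{Jo} and Jones-Smirnov \cite{JS} for boundaries of John and H\"older domains. McMullen \cite{Mc1} determined which invariant components of Kleinian groups are John domains.
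\item by Kahn \cite{Ka} for the Julia sets of Yoccoz polynomials.
\item by Lyubich-Merenkov-Mukherjee-Ntalampekos \cite{LMMN} for connected Julia sets of geometrically finite polynomials and limit sets of necklace reflection groups.
\end{enumerate}
Non-removability was proved
\begin{enumerate}
\item by Bishop \cite{Bi1,Bi2} for flexible curves, which he related to weldings that are singular for logarithmic capacity.
\item by Ntalampekos for the standard Sierpi\'nski gasket \cite{Nt1} and for all Sierpi\'nski carpets \cite{Nt2}. Both are special cases of Theorem \ref{criterion}.
\item for the quadratic Julia sets of Buff-Ch\'eritat \cite{BC}, which have positive area.
\end{enumerate}
From Bishop's work we borrow the principle that a boundary set of capacity zero can be sent far away, along thin tentacles, by a conformal map that hardly moves the interior. For the existence of weldings along closed laminations of capacity zero, see \cite{Gu}. The device of moving in many small steps, so that no one small set takes part in more than a few, goes back to Bing \cite{Bin}.

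\subsection{Broad Scheme of Proof}
We use the main theorem of \cite{Mj1}, whose proof loosely resembles ours in outline. One builds a ladder whose successive rungs are close, collapses (`electrocutes') the regions whose geometry cannot be controlled, and finally recovers the lost information. Our ladders are planar. Suppose for simplicity that $\Ch\setminus K$ is a single domain with Riemann map $\phi$.

\subsubsection{The Ladder:} Let $g$ be a homeomorphism that is conformal on $\phi(r\D)$. We want one that is conformal on $\phi(s\D)$, where $s$ is close to $1$. The disk $s\D$ is mapped conformally onto $r\D$ with thin tentacles attached. The longest tentacles almost reach the circle, at the places where distant prime ends are glued. The rest of $K$ must now be drawn into the space between the tentacles. We cut it by $N$ levels of nested crosscuts, the rungs, and send a rung of level $j$ a fraction $j/N$ of the way in. Each set that has to stay small meets at most two levels.

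\subsubsection{Electrocution and Recovery:} We have no control on the resulting homeomorphism $k$ between the rungs. However, if $c$ collapses the radial segments in $\phi(\{r\le|z|\le1\})$, then $c\circ k$ is close to the identity. Since $c$ is fixed before $k$ is chosen, this bounds from below the distance between images of distant points. Such bounds survive iteration, and they make the limit injective.

\subsubsection{Outline of the paper:} Section 2 collects the potential theory. Ladders are constructed in Section 3, and the criterion is proved in Section 4. Section 5 treats Kleinian groups, and Section 6 treats gaskets and Julia sets.

\subsubsection{Notation:} $\D$ is the unit disk, $\T$ its boundary and $d$ the spherical metric. For maps, $d(f,g)$ is the uniform distance, $\omega_f$ is the modulus of continuity and $fg$ is the composition. Homeomorphisms are orientation-preserving homeomorphisms of $\Ch$ unless otherwise stated.

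\subsection{Peano Continua and Contact Sets}
Let $K\subset\Ch$ be a locally connected continuum that is neither a point nor the sphere. We call the components of $\Ch\setminus K$ its {\bf faces}. They are simply connected, their boundaries are locally connected, and only finitely many have diameter greater than any given positive number \cite[Chapter VI]{Wh}. For each face $\Omega$ fix a Riemann map. By Carath\'eodory's theorem it extends continuously to $\phi_\Omega:\Db\to\overline\Omega$.

\begin{defn}
For distinct faces $\Omega,\Omega'$, the {\bf contact sets} are
\begin{align*}
X(\Omega,\Omega')&=\{\xi\in\T:\phi_\Omega(\xi)\in\partial\Omega'\},\\
X(\Omega,\Omega)&=\{\xi\in\T:\phi_\Omega(\xi)=\phi_\Omega(\xi')\text{ for some }\xi'\ne\xi\}.
\end{align*}
For $0<r<1$, the {\bf electrocution map} $c_{\Omega,r}:\Ch\to\Ch$ is the identity off $\Omega$, and on $\Omega$ is given by
$$c_{\Omega,r}(\phi_\Omega(z))=\phi_\Omega\big(z/\max(r,|z|)\big).$$
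It is continuous because $\phi_\Omega$ is continuous on $\Db$.
\end{defn}

\begin{lemma}\label{unlinked}
Let $\phi=\phi_\Omega$. Suppose that $\phi(\xi)=\phi(\xi')$ and $\phi(\zeta)=\phi(\zeta')$, and that $\{\xi,\xi'\}$ separates $\zeta$ from $\zeta'$ in $\T$. Then $\phi(\xi)=\phi(\zeta)$.
\end{lemma}

\begin{proof}
Otherwise the two chords map to Jordan curves that meet exactly once, and do so transversally.
\end{proof}

\section{Capacity}

\subsection{Polar Sets}
For a finite positive measure $\nu$ on $\T$ and a compact set $C\subset\T$, put
$$u^\nu(z)=\int\log\frac{4}{|z-\zeta|}\,d\nu(\zeta),\qquad
\capa(C)=\sup\{\nu(C):\operatorname{supp}\nu\subset C,\ u^\nu\le1\text{ on }\Db\}.$$
The kernel is positive on $\Db$. A subset of $\T$ is {\bf polar} if it lies in a Borel set that is null for every $\nu$ with bounded potential. Countable sets and countable unions of polar sets are polar. A compact set is polar if and only if its capacity is zero. Enlarging a compact set by a polar set, to another compact set, does not change its capacity.

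We use two classical facts \cite{Ra}. First, capacity is continuous along decreasing sequences of compact sets. Second, a finite union $C$ of nondegenerate closed arcs carries an {\bf equilibrium measure} of mass $\capa(C)>0$, whose potential is continuous on $\Db$, is at most $1$ there, and equals $1$ on $C$. The next Lemma is also classical.

\begin{lemma}\label{cover}
Let $E\subset\T$ be compact and let $A,b>0$. Suppose that for every $n\geq1$, $E$ is covered by at most $An$ sets of diameter at most $Ae^{-bn}$. Then $E$ is polar.
\end{lemma}

\begin{proof}
Let $\nu$ be a probability measure on $E$. By the Cauchy-Schwarz inequality, $(\nu\times\nu)\{|\xi-\zeta|\le Ae^{-bn}\}\ge 1/(An)$. Summing over $n$ gives $\int u^\nu d\nu=\infty$.
\end{proof}

\subsection{Separating Arcs}

\begin{lemma}\label{arcs}
Suppose that $X(\Omega,\Omega)$ is polar, and let $\phi=\phi_\Omega$. Let $Z\subset\T$ be compact, $\beta>\capa(Z)$ and $t>0$. Then there are finitely many closed arcs in $\T\setminus Z$, each of length less than $t$, such that their images under $\phi$ are pairwise disjoint and the complement of their interiors has capacity less than $\beta$.
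\end{lemma}

\begin{proof}
Add finitely many points to $Z$ so that all its complementary arcs have length less than $t$. Let $Z'$ consist of $Z$ together with those $\xi\notin Z$ for which $\phi(\xi)=\phi(\xi')$ for some $\xi'$ outside the component of $\T\setminus Z$ containing $\xi$. Then $Z'$ is closed, by continuity of $\phi$. Also $Z'\setminus Z$ is polar, so $\capa(Z')<\beta$.

We claim that distinct components of $\T\setminus Z'$ have disjoint images. Suppose that $\xi,\xi'\notin Z'$ and $\phi(\xi)=\phi(\xi')$. Then $\xi,\xi'$ lie in the same component $G$ of $\T\setminus Z$. If some $\zeta\in Z'$ lay between them in $G$, we would have $\phi(\zeta)=\phi(\zeta')$ with $\zeta'\notin G$. Lemma \ref{unlinked} would give $\phi(\xi)=\phi(\zeta')$, so that $\xi\in Z'$. This proves the claim.

Now take a large closed arc in each of a large finite number of components of $\T\setminus Z'$, and use the continuity of capacity.
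\end{proof}

\subsection{Starlike Maps}

\begin{lemma}\label{star}
Fix $r,a\in(0,1)$ and $N\ge1$. Let $\mu$ be a measure on $\T$ of mass at most $\kappa<1$ whose potential $u$ is at most $N$. For $z\in\D$ put
$$\rho(z)=rze^{F(z)},\qquad F(z)=a\int\log\frac4{1-z\bar\zeta}\,d\mu(\zeta).$$
\begin{enumerate}
\item $\operatorname{Re}F=au$ and $|\operatorname{Im}F|\le2\kappa$.
\item $\rho$ is univalent, and $\arg\rho$ is strictly increasing along each circle $|z|=s$.
\item The area of $\rho(\D)\setminus r\D$ tends to zero with $\kappa$, uniformly in $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is immediate. Since $\operatorname{Re}\frac{v}{1-v}>-\frac12$ for $|v|<1$, we have $\operatorname{Re}(z\rho'/\rho)\ge1-a\kappa/2>0$. So $\rho$ is starlike, which gives (2). For (3), expand $F$ in a power series to get
$$\int_\D|F'|^2=\pi a^2\sum_{n\ge1}\frac{|\hat\mu(n)|^2}{n}\le\pi a^2\int u\,d\mu\le\pi a^2N\kappa.$$
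As $\kappa\to0$, $e^F$ tends to $1$ locally uniformly, and $|e^F|\le e^{aN}$. Hence $\rho'=re^F(1+zF')$ tends to $r$ in $L^2(\D)$, and the area of $\rho(\D)$ tends to $\pi r^2$. Finally $\rho(\D)$ eventually contains any given compact subset of $r\D$.
\end{proof}

\section{Constructing Ladders}

In this section we fix
\begin{itemize}
\item a face $\Omega$ with $X(\Omega,\Omega)$ polar, and write $\phi=\phi_\Omega$ and $c_r=c_{\Omega,r}$;
\item a finite, possibly empty, union $P\subset\Ch\setminus\Omega$ of nondegenerate continua, with $\phi^{-1}(P)$ polar;
\item a collection $\WW$ of faces $W\ne\Omega$, each with $X(\Omega,W)$ polar.
\end{itemize}

\begin{prop}\label{step}
Let $0<r<1$, and let $g$ be a homeomorphism that is conformal near $\phi(r\Db)$. For every $\eta>0$ there exist $s\in(1-\eta,1)$ and homeomorphisms $k,w$ such that the following hold.
\begin{enumerate}
\item $wgk$ is conformal near $\phi(s\Db)$. The map $w$ is conformal off a compact subset of $g(\Omega)$, and $d(w,\id)<\eta$. The map $k$ is the identity on $P$.
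\item $d(c_rk,\id)<\eta$.
\item $d(kc_s,k)<\eta$.
\item For each $W\in\WW$, either $k$ moves every point of $W$ by less than $\eta$, or $\diam k(W)<\eta$.
\end{enumerate}
\end{prop}

The proof takes up the rest of the section. We choose a small $t\in(0,1-r)$ and put $m_0=1-t$. Next we choose an integer $N\geq3$ with $a=\frac1N\log(m_0/r)<t$, and put $m_j=m_0e^{-aj}$. Thus $m_N=r$ and $0<m_j-m_{j+1}<t$ for $j\ge0$. Last we choose $\kappa\in(0,t)$, which will be fixed in Section \ref{conf}.

We write $x\approx y$ if $d(x,y)$ is bounded by a quantity that depends only on $\phi,r,t$ and tends to zero with $t$. A set is {\it small} if its diameter has such a bound. These bounds do not involve $N$ or $\kappa$.

\subsection{The Levels}\label{levels}
We shall choose finite families $\II_1,\dots,\II_N$ of closed arcs of $\T$, and an open set $V_I\supset\phi(I)$ for each arc $I$. An arc in $\II_j$ has {\bf level} $j$. Let $V_j=\bigcup_{I\in\II_j}V_I$, and let $C_j$ be the complement in $\T$ of the interiors of the arcs of level $j$. Let $\mu_j$ be the equilibrium measure of $C_j$ and $u_j$ its potential. We set $\II_{N+1}=\emptyset$.

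\begin{lemma}\label{levlemma}
The choices can be made so that:
\begin{enumerate}
\item[(a)] Each arc $I$ has length less than $t$, and $V_I$ lies in the $t$-neighborhood of $\phi(I)$. The sets $V_I$ of a given level are pairwise disjoint, and $V_1\cap P=\emptyset$.
\item[(b)] Each $J\in\II_{j+1}$ lies in the interior of an arc $I\in\II_j$, its {\bf parent}, and $\overline{V_J}\subset V_I\setminus\phi(C_j)$.
\item[(c)] No $W\in\WW$ meets both $V_{j+1}$ and $\Ch\setminus V_j$.
\item[(d)] $u_j<1/N$ on the arcs of level $j+1$.
\item[(e)] $\sum_j\capa(C_j)<\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{arcs}, applied to $\phi^{-1}(P)$, gives $\II_1$ with $\capa(C_1)<\kappa(N+1)^{-N}$. The compact sets $\phi(I)$ are disjoint from each other and from $P$, so they have neighborhoods as in (a).

Suppose that level $j<N$ has been chosen. Let $B$ be the union of $\Ch\setminus V_j$, of $\phi(C_j)$, and of the closures of all $W\in\WW$ that are not contained in $V_j$. It is closed because the diameters of the faces tend to zero. Put
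$$Z=\{\xi\in\T:\phi(\xi)\in B\ \text{ or }\ u_j(\xi)\ge1/N\}.$$
If $\xi\notin C_j$ then $\phi(\xi)\in V_j$. If also $\phi(\xi)\in B$, then $\xi$ lies in $X(\Omega,\Omega)$ or in $X(\Omega,W)$ for some $W\in\WW$. Since $u_j=1$ on $C_j$, it follows that $u_j\ge1/N$ on $Z$ outside a polar set. So for any $\nu$ supported in $Z$ with $u^\nu\le1$,
$$\frac{\nu(Z)}{N}\le\int u_j\,d\nu=\int u^\nu d\mu_j\le\capa(C_j).$$
Hence $\capa(Z)\le N\capa(C_j)$. Lemma \ref{arcs} gives $\II_{j+1}$, disjoint from $Z\supset C_j$, with $\capa(C_{j+1})<(N+1)\capa(C_j)$. Choose the $V_J$ small enough to satisfy (a) and $\overline{V_J}\subset V_I\setminus B$. Then (b), (c) and (d) hold. Item (e) follows by summing the bounds on the capacities.
\end{proof}

Let $\mu=\sum\mu_j$ and $u=\sum u_j\le N$, and let $\rho$ be the map of Lemma \ref{star}. Put $\rho_0(z)=rze^{au(z)}$. This is continuous on $\Db$, and $|\rho-\rho_0|\le2t$ on $\D$.

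On an arc of level $j$ we have $u_i<1/N$ for all $i<j$, so $u<N-j+2$. On $C_{j+1}$ we have $u_i=1$ for all $i>j$, so $u\ge N-j$. For $s<1$ and $\xi\in\T$, put $R(\xi)=|\rho(s\xi)|<m_0$, and call $\ell_\xi=\phi([s,1]\xi)$ the {\bf ray} over $\xi$. By compactness we may fix $s\in(1-t,1)$ so close to $1$ that, for $1\le j\le N$:
\begin{enumerate}
\item[(S1)] $R<m_{j-2}$ on the arcs of level $j$, and $R>m_{j+1}$ on $C_{j+1}$.
\item[(S2)] $\ell_\xi\subset V_I$ for $\xi\in I\in\II_j$, and $\ell_\xi\cap\overline{V_{j+1}}=\emptyset$ for $\xi\in C_j$.
\item[(S3)] $|\rho_0(z)-\rho_0(z')|<t$ whenever $|z-z'|\le1-s$.
\end{enumerate}

\subsection{The Rungs}
Let $Y=\Ch\setminus\phi(s\D)$. This is a closed Jordan disk, and it contains $K$ and all the faces other than $\Omega$.

\begin{lemma}
For each $I\in\II_j$ there is a crosscut $\gamma_I$ of $Y$ that joins the endpoints of $\phi(sI)$ and lies in $V_I\setminus\overline{V_{j+1}}$.
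\end{lemma}

\begin{proof}
Let $A$ be the union of the sets $\overline{V_J}\cap Y$ over the children $J$ of $I$, and let $A'=Y\setminus V_I$. These are disjoint closed sets. By (S2), $A'$ misses $\phi(sI)$. If $\phi(s\xi)\in A$, then (S2) shows that $\xi$ is interior to an arc of level $j$. This arc must be $I$, since the sets $V_{I'}$ of level $j$ are disjoint.

So each of $A,A'$ misses one of the two arcs of $\partial Y$ that join the endpoints of $\phi(sI)$, and neither separates these points in $Y$. By the Phragm\'en-Brouwer property of the closed disk, $A\cup A'$ does not separate them either. A path joining them in $Y\setminus(A\cup A')$ can be pushed into the interior of $Y$, keeping its endpoints, and made simple.
\end{proof}

The arcs $\gamma_I$ are pairwise disjoint. We call them {\bf rungs}, and their union the {\bf ladder}. Let $\Delta_I\subset Y$ be the closed disk bounded by $\gamma_I\cup\phi(sI)$. These disks are nested or disjoint according as the arcs are. The ladder cuts $Y$ into closed Jordan disks, which we call {\bf blocks}. There is one block of level $0$, outside all the $\Delta_I$. For each $I\in\II_j$ there is one block of level $j$, namely the closure of $\Delta_I$ minus the disks of its children.

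We record three facts.
\begin{itemize}
\item Each $\Delta_I$ is small. Indeed its boundary lies in the small set $V_I$, near $K$, and it does not contain $\phi(0)$.
\item For $t$ small, $P$ lies in the block of level $0$. Its continua miss every $\partial\Delta_I$ and are too large to lie inside $\Delta_I$.
\item If $\xi$ lies in a child of $I$, then $\ell_\xi\subset\Delta_I\setminus\gamma_I$. This ray starts on $\phi(sI)$, and misses $\gamma_I$ by (S2).
\end{itemize}

\begin{lemma}\label{two}
Let $L$ be a ray or an element of $\WW$. Then the rungs that meet $L$ belong to at most two consecutive levels.
\end{lemma}

\begin{proof}
Suppose that $L$ meets a rung of level $j\le N-2$. Then $L\not\subset V_{j+1}$. If $L\in\WW$, Lemma \ref{levlemma}(c) shows that $L$ misses $V_{j+2}$. If $L=\ell_\xi$, then (S2) shows first that $\xi\in C_{j+1}$, and then that $L$ misses $V_{j+2}$. All rungs of level at least $j+2$ lie in $V_{j+2}$.
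\end{proof}

\subsection{The Model Ladder}
Write $\rho(se^{i\theta})=R(e^{i\theta})e^{i\alpha(\theta)}$, where $\alpha$ is increasing and $|\alpha(\theta)-\theta|\le2t$. Let $\alpha_m=\alpha$ for $m\le m_0$, and let $\alpha_m$ pass linearly from $\alpha$ to the identity as $m$ goes from $m_0$ to $1$. The map $(m,e^{i\theta})\mapsto me^{i\alpha_m(\theta)}$ takes $\{R(e^{i\theta})\le m\le1\}$ homeomorphically onto $\Db\setminus\rho(s\D)$. Put
$$\chi(m,e^{i\theta})=\phi(me^{i\alpha_m(\theta)}),\qquad\text{so that}\quad\chi(m,\xi)\approx\phi(m\xi).$$

Define a homeomorphism $k_0$ as follows. Off $\Omega$ it is the identity. On $\phi(s\Db)$ it is $\phi\rho\phi^{-1}$. It takes each ray $\ell_\xi$ onto $\chi([R(\xi),1]\times\{\xi\})$, linearly in the parameters. The map $k_0$ is continuous along $\partial\Omega$, since on $\overline\Omega$ it is induced by a homeomorphism of $\Db$ that fixes $\T$ pointwise.

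We now define {\bf model rungs} $\gamma_I'$ in the disk $k_0(Y)$.
\begin{itemize}
\item If $I$ has level $1$, then $\gamma'_I=k_0(\gamma_I)$.
\item If $I$ has level $j\ge2$, consider the box $\{(m,\xi):\xi\in I,\ R(\xi)\le m\le m_{j-2}\}$. It has positive height everywhere, by (S1). Let $\gamma_I'$ be the image under $\chi$ of its two vertical sides and its top.
\end{itemize}
Model rungs of level at least $2$ are pairwise disjoint, because a child has a lower box than its parent and lies over the interior of the parent. They lie in $k_0(V_2)$ by (S2), so they also miss the model rungs of level $1$. Thus the $\gamma_I'$ are disjoint crosscuts of $k_0(Y)$, and $k_0$ takes the endpoints of $\gamma_I$ to those of $\gamma'_I$. They cut $k_0(Y)$ into {\bf model blocks}, in the same pattern as the blocks of $Y$.

Define $k$ to be $k_0$ on $\phi(s\Db)$ and on the block of level $0$. On each remaining rung let $k$ be a homeomorphism $\gamma_I\to\gamma_I'$ that agrees with $k_0$ at the endpoints. Extend $k$ by the Schoenflies theorem so that it takes each block onto its model block. Then $k$ is a homeomorphism of $\Ch$, and it is the identity on $P$.

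\begin{lemma}\label{position}
\begin{enumerate}
\item On the block of level $0$ we have $k(x)\approx x$, and $k(x)=x$ if $x\notin\Omega$.
\item Let $\xi\in I\in\II_1$, and let $x\in\Delta_I$ lie in a block of level $j\ge1$. Then $x\approx\phi(\xi)$ and $k(x)\approx\phi(m_j\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y\in\ell_\zeta$ and $k_0(y)=\chi(m,\zeta)$ with $m\ge m_2$, then
\begin{equation}\label{near}
k_0(y)\approx\phi(\zeta)\approx y.
\end{equation}
Suppose that $x\in\ell_\zeta$ lies in the block of level $0$. Then $\zeta$ is in no arc of level $2$, so $R(\zeta)>m_2$ and (\ref{near}) applies. This gives (1).

In (2), $x\approx\phi(\xi)$ because $\Delta_I$ is small. Suppose that $j=1$. An interior point of the model block is $k_0(y)$ for some $y\in\Delta_I$. If $y\notin\Omega$, then $k_0(y)=y$. Otherwise $k_0(y)=\chi(m,\zeta)$, and there are two cases. Either $\zeta$ is in no arc of level $2$, and $m>m_2$. Or $\zeta$ is in a child of $I$ and the point lies above the box, so that $m>m_0$. By (\ref{near}), the whole model block is close to $\Delta_I$. Hence $k(x)\approx\phi(\xi)\approx\phi(m_1\xi)$.

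If $j\ge2$, then (S1) shows that the model block lies in the image under $\chi$ of $[m_{j+1},m_{j-2}]\times I$. Hence $k(x)\approx\phi(m_j\xi)$.
\end{proof}

\subsection{The Estimates}
We verify Items (2)--(4) of Proposition \ref{step} for all sufficiently small $t$, whatever the value of $\kappa$.

\smallskip

\noindent {\bf Item (4):} Let $L$ be a ray or an element of $\WW$. Since $L$ is connected, Lemma \ref{two} shows that it lies in blocks of at most three consecutive levels. If it meets the block of level $0$, then $k(x)\approx x$ on $L$ by Lemma \ref{position}, as $1-m_2<3t$. Otherwise $L$ lies in a single $\Delta_I$ of level $1$, and $k(L)$ is small by Lemma \ref{position}(2). This proves (4). Rays are small, so it also proves that every $k(\ell_\xi)$ is small.

\smallskip

\noindent {\bf Item (3):} We have $k\phi(z)\approx\phi\rho_0(z)$ for $|z|\le s$. By (S3) and the smallness of $k(\ell_\xi)$, the same holds on all of $\Db$. The map $z\mapsto z/\max(s,|z|)$ moves points by at most $1-s$. So (S3) gives $kc_s(x)\approx k(x)$ on $\Omega$. Off $\Omega$, $c_s$ is the identity.

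\smallskip

\noindent {\bf Item (2):} The map $c_r$ is uniformly continuous and depends only on $\phi$ and $r$. If $x$ is in a block of level $j\ge1$, then $m_j\ge r$, and so
$$c_rk(x)\approx c_r\phi(m_j\xi)=\phi(\xi)\approx x.$$
Let $x$ be in the block of level $0$. If $x\notin\Omega$ then $c_rk(x)=x$. If $x\in\ell_\zeta$ then $c_rk(x)\approx c_r(x)=\phi(\zeta)\approx x$.

Finally let $x=\phi(z)$ with $|z|\le s$. Then $c_rk(x)\approx c_r\phi\rho_0(z)=\phi(z')$, where $z'$ has the same argument as $z$ and $|z'|=\min(1,|z|e^{au(z)})$. If $|z|\ge1-t$, then $|z'-z|\le t$. If $|z|<1-t$, then $u(z)\le t\log(4/t)$. In both cases $\phi(z')\approx x$.

\subsection{Restoring Conformality}\label{conf}
Fix $t<\eta$ so that Items (2)--(4) hold, and fix $N$. Suppose first that $g$ is a diffeomorphism on $\Omega$. By the measurable Riemann mapping theorem \cite{AIM}, there is a quasiconformal homeomorphism $w$, fixing $0,1,\infty$, whose Beltrami coefficient is that of $(g\phi)^{-1}$ on $g\phi\rho(s\D)$ and is zero elsewhere. Then $wgk\phi=wg\phi\rho$ is conformal on $s\D$.

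Now $\rho(\D)\subset m_0\Db$. On this compact disk $g\phi$ has bounded dilatation and bounded Jacobian, with bounds independent of $\kappa$. The coefficient of $w$ vanishes outside $g\phi(\rho(\D)\setminus r\D)$. By Lemma \ref{star}(3), the spherical area of this set tends to zero with $\kappa$. Normalized solutions of uniformly bounded dilatation converge uniformly when their coefficients converge in measure. So we may choose $\kappa$ with $d(w,\id)<\eta$. After decreasing $s$ very slightly, without changing $k$ or $w$, we have all of (1)--(4).

In general, we use the approximation of surface homeomorphisms by diffeomorphisms \cite{Mu}. It gives a homeomorphism $e$, arbitrarily close to the identity and equal to it off $\Omega$ and near $\phi(r\Db)$, such that $ge$ is a diffeomorphism on $\Omega$. Apply the above to $ge$ and $\eta/2$, and replace $k$ by $ek$. This proves Proposition \ref{step}. $\Box$

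\section{Recovery}

\begin{defn}
$K$ has {\bf polar contacts} if there is a face $\Omega_*$ such that all the contact sets $X(\Omega,\Omega')$, including those with $\Omega=\Omega'$, are polar, with the possible exception of the sets $X(\Omega,\Omega_*)$ for $\Omega\ne\Omega_*$.
\end{defn}

The exception is needed only for Julia sets. Throughout this section $K$ has polar contacts.

\subsection{Approximate Solutions}
An {\bf approximate solution} is a homeomorphism $g$ together with a radius $r_\Omega\in(0,1)$ for each face, such that $g$ is conformal near every $\phi_\Omega(r_\Omega\Db)$. Let $c$ be the map that equals $c_{\Omega,r_\Omega}$ on each face $\Omega$ and is the identity on $K$. It is continuous, since the diameters of the faces tend to zero. Put
$$\err(g)=d(gc,g),\qquad q_g=c\,g^{-1}.$$

By the Schoenflies theorem, a homeomorphism can be altered in a small disk about $\phi_W(0)$ so as to be conformal near that point. This can be done in any collection of faces $W$ at once. It amounts to precomposing with a homeomorphism that preserves each of these faces and is the identity elsewhere. We call this {\bf adjusting} the map in those faces.

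\begin{lemma}\label{round}
Let $g$ be an approximate solution and $\epsilon>0$. There is an approximate solution $g'$, with radii $r'_\Omega$, such that
$$\err(g')<\epsilon,\qquad d(q_g\,g',\id)<\epsilon,$$
and $r'_\Omega>1-\epsilon$ whenever $\diam\Omega>\epsilon$.
\end{lemma}

\begin{proof}
Choose faces $\Omega_1,\dots,\Omega_n$, with $\Omega_n=\Omega_*$, such that every other face $W$ has $\diam W\le\epsilon/4$ and $\diam g(W)\le\epsilon/4$. Let $\WW$ be the collection of these other faces. Write $\phi_j,r_j$ for the Riemann map and radius of $\Omega_j$, and let $c^j=c_{\Omega_j,r_j}$. Choose $r_j^+\in(r_j,1)$ so that $g$ is conformal on $\phi_j(r_j^+\D)$.

Put $g_0=g$. For $j=1,\dots,n$, apply Proposition \ref{step} to $\Omega_j$, $r_j$, $g_{j-1}$ and $\WW$, with
$$P=\bigcup_{i<j}\overline{\Omega_i}\ \cup\ \bigcup_{i>j}\phi_i(r_i^+\Db)$$
and a constant $\eta_j$. The polarity hypotheses hold because $\Omega_*$ comes last. We obtain $s_j$ and $g_j=w_jg_{j-1}k_j$. By Item (1) and induction, $g_j$ is conformal near $\phi_i(s_i\Db)$ for $i\le j$, and on $\phi_i(r_i^+\D)$ for $i>j$.

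Let $\theta_j=2\eta_j+2\omega_{g_{j-1}}(\eta_j)$. We choose the $\eta_j$ successively so that $\sum\theta_j<\epsilon/2$. On $\overline{\Omega_j}$ we have $g_n=w_n\cdots w_{j+1}g_j$. So Item (3) gives
$$d(g_nc_{\Omega_j,s_j},g_n)<\epsilon/2.$$
For $W\in\WW$, Item (4) gives $\diam g_j(W)\le\diam g_{j-1}(W)+\theta_j$. Hence $\diam g_n(W)<3\epsilon/4$.

Next put $p_0=\id$ and $p_j=c^j\cdots c^1g^{-1}g_j$. Then $p_j=c^jp_{j-1}g_{j-1}^{-1}g_j$, so
$$d(p_j,\id)\le\omega_{c^j}\big(d(p_{j-1},\id)\big)+d\big(c^j(g_{j-1}^{-1}w_jg_{j-1})k_j,\ \id\big).$$
Once $g_{j-1}$ is fixed, the last term tends to zero with $\eta_j$, by Items (1) and (2). The maps $c^j$ were fixed in advance. We may therefore also require of the $\eta_j$ that $d(p_n,\id)<\epsilon/4$. Since $q_gg_n$ is within $\epsilon/4$ of $p_n$, we get $d(q_gg_n,\id)<\epsilon/2$.

Let $g'$ be obtained by adjusting $g_n$ in the faces of $\WW$, and take $s_j$ as the radius of $\Omega_j$. The adjustment precomposes $g_n$ with a map within $\epsilon/4$ of the identity, and it does not change the sets $g_n(W)$. All the assertions follow.
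\end{proof}

\subsection{Passing to the Limit}

\begin{theorem}\label{criterion}
Let $K\subset\Ch$ be a locally connected continuum, neither a point nor the sphere, with polar contacts. Then $K$ is not removable. Moreover, for any face $\Omega$, every univalent map $\psi:\D\to\Ch$ is a locally uniform limit of maps $h\phi_\Omega$, where $h$ is a homeomorphism that is conformal off $K$.
\end{theorem}

\begin{proof}
We may assume that $\psi$ is univalent near $\Db$. By the Schoenflies theorem there is a homeomorphism $g_0$ with $g_0\phi_\Omega(z/2)=\psi(z)$ for $z$ near $\Db$. Adjusting it in the other faces makes it an approximate solution with $r_\Omega=1/2$.

Fix $\epsilon_0>0$. Given $g_n$ and $\epsilon_n$, write $q_n=q_{g_n}$ and choose $0<\epsilon_{n+1}\le\epsilon_n/2$ with
$$\omega_{g_n}(\epsilon_{n+1})\le\epsilon_n,\qquad\omega_{q_n}(4\epsilon_{n+1})\le\epsilon_n.$$
Let $g_{n+1}$ be given by Lemma \ref{round}, applied to $g_n$ and $\epsilon_{n+1}$.

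The map $g_nq_ng_{n+1}$ is within $\err(g_n)$ of $g_{n+1}$, and within $\omega_{g_n}(\epsilon_{n+1})$ of $g_n$. So $d(g_n,g_{n+1})\le2\epsilon_n$ for $n\ge1$. The $g_n$ therefore converge uniformly to a continuous map $h$, with $d(h,g_{n+1})\le4\epsilon_{n+1}$ for $n\geq0$. Hence
$$d(q_nh,\id)\le\omega_{q_n}(4\epsilon_{n+1})+\epsilon_{n+1}\le2\epsilon_n\qquad(n\ge0).$$
If $h(x)=h(y)$, then $d(x,y)\le4\epsilon_n$ for all $n$. So $h$ is a continuous injection of the sphere, and thus a homeomorphism. The radii of each face tend to $1$, so $h$ is holomorphic on each face.

Now let $\epsilon_0\to0$, and let $c$ be the electrocution map of $g_0$. Then $cg_0^{-1}h$ tends to the identity uniformly. For $z\in\D$, the only preimage of $\phi_\Omega(z)$ under $c$ is $\phi_\Omega(z/2)$. By compactness, $h\phi_\Omega(z)\to g_0\phi_\Omega(z/2)=\psi(z)$ locally uniformly.

If $K$ were removable, every such $h$ would be a M\"obius transformation. Every univalent $\psi$ would then have the same Schwarzian derivative as $\phi_\Omega$, which is false.
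\end{proof}

\section{Limit Sets of Kleinian Groups}

All Kleinian groups in this section are finitely generated and non-elementary. By Selberg's lemma we may take them to be torsion-free, since a subgroup of finite index has the same limit set. The following theorem places limit sets in the setting of Theorem \ref{criterion}.

\begin{theorem}[Mj \cite{Mj1}]\label{lc}
If $\Lambda_\Gamma$ is connected, then it is locally connected.
\end{theorem}

Let $\Gamma_\Omega$ be the stabilizer of a component $\Omega$ of $\Ch\setminus\Lambda_\Gamma$. By the Ahlfors finiteness theorem \cite{Ah}, $\Omega/\Gamma_\Omega$ has finite hyperbolic area. We shall also use the following.

\begin{theorem}[Maskit \cite{Ma}]\label{maskit}
For distinct components $\Omega,\Omega'$, the set $\partial\Omega\cap\partial\Omega'$ is the limit set of $\Gamma_\Omega\cap\Gamma_{\Omega'}$.
\end{theorem}

\subsection{Geodesic Laminations}
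We recall three standard facts about a geodesic lamination on a hyperbolic surface of finite area \cite{CEG}. It has area zero. It can be enlarged so that its complement is a finite union of ideal triangles. The ideal boundary of a lift of a complementary region consists of endpoints of leaves and the limit set of the stabilizer of that lift.

\begin{lemma}\label{lam}
Let $\Phi$ be a torsion-free Fuchsian group of finite coarea acting on $\D$, and let $\lambda$ be a $\Phi$-invariant geodesic lamination. Then the set of endpoints of leaves of $\lambda$ is polar.
\end{lemma}

\begin{proof}
We may assume that the complement of $\lambda$ consists of finitely many orbits of ideal triangles. By Fubini's theorem, each leaf crosses one of countably many compact geodesic segments $\sigma$ that meet $\lambda$ in a set of length zero and at angles bounded below. Fix such a $\sigma$ and a point $o\in\sigma$. For a complementary triangle $T$, let $n(T)$ be the distance from $o$ to its center.

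The number of triangles meeting $\sigma$ with $n(T)\le n$ is $O(n)$. Indeed, write $T=\gamma T_0$ with $T_0$ in a finite set of representatives. Then $\gamma^{-1}o$ lies within a bounded distance of $T_0$ and within $n$ of its center. The $1$-neighborhood of this region has area $O(n)$, and the orbit of $o$ is uniformly separated.

Next, $\sigma\cap T$ has length $O(e^{-n(T)})$, since for large $n(T)$ the segment crosses a spike of that width at a definite angle. Remove from $\sigma$ the open triangles with $n(T)\le n$. What remains is a union of $O(n)$ segments, of total length $O(\sum_{i\ge n}ie^{-i})=O(e^{-n/2})$. Since the leaves are disjoint, their endpoints on either side of $\sigma$ are Lipschitz functions on $\sigma\cap\lambda$. Now apply Lemma \ref{cover}.
\end{proof}

\begin{prop}\label{klein}
Suppose that $\Lambda_\Gamma\ne\Ch$ is connected, and that $\Gamma_\Omega\cap\Gamma_{\Omega'}$ is elementary for all distinct faces $\Omega,\Omega'$. Then $\Lambda_\Gamma$ has polar contacts, and hence is not removable.
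\end{prop}

\begin{proof}
By Theorem \ref{lc}, $\phi=\phi_\Omega$ is continuous on $\Db$. Consider the convex hulls in $\D$ of those fibers of $\phi$ that contain more than one point. They are pairwise disjoint by Lemma \ref{unlinked}. The closure of the union of their boundary geodesics is therefore a lamination $\lambda$. It is invariant under $\phi^{-1}\Gamma_\Omega\phi$, which has finite coarea.

Each hull is a leaf of $\lambda$, or is the closure of one of the countably many complementary regions. The stabilizer in $\Gamma_\Omega$ of such a region fixes the image of the fiber, so it is elementary. Hence all but at most two points of that fiber are endpoints of leaves. By Lemma \ref{lam}, $X(\Omega,\Omega)$ is polar.

For $\Omega'\ne\Omega$, Theorem \ref{maskit} shows that $\partial\Omega\cap\partial\Omega'$ has at most two points. So $X(\Omega,\Omega')\setminus X(\Omega,\Omega)$ has at most two points, and $X(\Omega,\Omega')$ is polar.
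\end{proof}

The limit set of a simply degenerate surface group without accidental parabolics has a single face. Proposition \ref{klein} and Theorem \ref{criterion} give the following.

\begin{cor}\label{flexible}
Let $\phi$ be the Riemann map of the domain of discontinuity of such a group. Then every univalent map of $\D$ is a locally uniform limit of univalent maps that extend to continuous surjections $\Db\to\Ch$ with exactly the same fibers as $\phi$.
\end{cor}

\subsection{Geometrically Infinite Groups}
A degenerate end may be compressible, so we cannot in general pass to a simply degenerate subgroup. We use the subgroup carried by the end.

Let $\Gamma$ be geometrically infinite. By the Tameness Theorem \cite{Ag,CG} and \cite{Ca}, the complement of the cusps in $\Hyp^3/\Gamma$ has a degenerate end, with a neighborhood $E$ homeomorphic to $S\times[0,\infty)$ for a compact connected surface $S$. Let $G$ be the image of $\pi_1(E)$ in $\Gamma$. Then $E$ lifts homeomorphically to $\Hyp^3/G$. The end is still degenerate there, because the hyperbolic surfaces that exit it lift too. In particular it has a neighborhood inside the convex core. Writing $E_\tau=S\times[\tau,\infty)$, we have:
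\begin{enumerate}
\item[(E1)] $G$ is finitely generated and non-elementary, and $\pi_1(E_\tau)\to G$ is onto.
\item[(E2)] For large $\tau$, $E_\tau$ lies in the convex core of $\Hyp^3/G$ and misses any given compact set.
\end{enumerate}

\begin{lemma}\label{nosep}
Let $A<G$ be trivial or generated by a loxodromic element. Let $J\subset\Ch$ be a Jordan curve with $J\cap\Lambda_G=\Lambda_A$, and suppose that both components of $\Ch\setminus J$ are $A$-invariant. Then $\Lambda_G$ does not meet both components.
\end{lemma}

\begin{proof}
Let $v(x)$ be the normalized visual measure, seen from $x\in\Hyp^3$, of one component. Then $v$ tends to $1$ at points of that component and to $0$ at points of the other. Let $\Sigma$ be the intersection of $\{v=\frac12\}$ with the convex hull of $\Lambda_G$. It is $A$-invariant and accumulates on $\Ch$ only in $\Lambda_A$. Since $A$ acts cocompactly on $(\Hyp^3\cup\Ch)\setminus\Lambda_A$, the image of $\Sigma$ in $\Hyp^3/G$ is compact.

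For large $\tau$, (E2) shows that $v\ne\frac12$ on the preimage of $E_\tau$ in $\Hyp^3$. This preimage is connected by (E1). Being $G$-invariant, it accumulates at every point of $\Lambda_G$. The Lemma follows.
\end{proof}

\begin{theorem}\label{main}
The limit set of a finitely generated, geometrically infinite Kleinian group $\Gamma$ is not removable.
\end{theorem}

\begin{proof}
It suffices to show that $\Lambda_G\subset\Lambda_\Gamma$ is not removable. This is clear if $\Lambda_G=\Ch$, so assume otherwise. If $\Lambda_G$ were disconnected, a Jordan curve in its complement would separate it. This contradicts Lemma \ref{nosep} with $A$ trivial.

Suppose that a loxodromic $\gamma\in G$ preserves two distinct faces $\Omega,\Omega'$. Each face is a disk, and so contains an embedded line on which $\gamma$ acts cocompactly. These two lines and the fixed points of $\gamma$ form a Jordan curve $J$. Each component of $\Ch\setminus J$ is invariant under $\gamma^2$. Each also meets both $\Omega$ and $\Omega'$, and therefore meets $\Lambda_G$. This again contradicts Lemma \ref{nosep}.

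So $G_\Omega\cap G_{\Omega'}$ contains no loxodromic element and is elementary. Proposition \ref{klein} completes the proof.
\end{proof}

\begin{cor}
Suppose that $\Gamma$ has no parabolics and preserves a component of its domain of discontinuity. Then $\Lambda_\Gamma$ is removable if and only if $\Gamma$ is geometrically finite.
\end{cor}

\begin{proof}
If $\Gamma$ is geometrically finite, the invariant component is a John domain \cite{Mc1}. Its boundary $\Lambda_\Gamma$ is therefore removable \cite{Jo,JS}. The converse is Theorem \ref{main}.
\end{proof}

\section{Modifications for Gaskets and Julia Sets}

\subsection{Gaskets}

\begin{theorem}\label{gasket}
Let $K$ be a nondegenerate locally connected continuum whose faces are Jordan domains, the closures of any two of which meet in a countable set. Then $K$ is not removable. In particular, no image of the Apollonian or the Sierpi\'nski gasket under a homeomorphism of $\Ch$ is removable.
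\end{theorem}

\begin{proof}
All contact sets are countable, so Theorem \ref{criterion} applies. Both gaskets are locally connected, and their faces are Jordan domains whose closures meet in finite sets. These properties are preserved by homeomorphisms of $\Ch$, of either orientation.
\end{proof}

\subsection{Siegel Julia Sets}

\begin{theorem}\label{siegel}
Let $f$ be a quadratic polynomial with a Siegel fixed point, and suppose that its Julia set $K$ is locally connected. Then $K$ is not removable.
\end{theorem}

\begin{proof}
Let $\Omega_*$ be the basin of infinity. Take $\phi=\phi_{\Omega_*}$ to be the B\"ottcher parametrization, so that $f\phi(\xi)=\phi(\xi^2)$. The other faces are the components of the iterated preimages of the Siegel disk $\Omega_0$ \cite{Mi}. A Jordan curve in the filled Julia set bounds an open disk contained in a single face. So the bounded faces are Jordan domains, and the closures of two of them share at most one point. It remains to show that the sets $X(\Omega_*,\Omega)$ are polar, for all faces $\Omega$.

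We use two known facts. Since $K$ is locally connected, the critical point lies on $\partial\Omega_0$ (Douady and Sullivan, see \cite[\S18]{Mi}). Also, every point at which more than one external ray lands is eventually mapped to the critical point (Zakeri \cite{Za}). It follows that every $X(\Omega_*,\Omega)$ lies in the union of the iterated preimages of $C=X(\Omega_*,\Omega_0)$ under squaring. Squaring is locally biLipschitz, so it is enough to show that $C$ is polar.

On $\partial\Omega_0$, $f$ is conjugate to an irrational rotation. So the critical value is never mapped to the critical point, and exactly one ray lands at it. Hence exactly two rays, with opposite angles, land at the critical point. The disk $\Omega_0$ lies on one side of their union. Thus $C$ lies in a closed semicircle $H$.

Put $H_0=H$ and $H_{n+1}=\{\xi\in H:\xi^2\in H_n\}$. Since $C$ is forward invariant, $C\subset H_n$ for all $n$. Squaring doubles lengths, and on $H$ it identifies only the two endpoints. By induction, $H_n$ is a union of at most $n+1$ disjoint closed arcs or points, each of length at most $2^{-n}\pi$. By Lemma \ref{cover}, $C$ is polar. So $K$ has polar contacts, and Theorem \ref{criterion} applies.
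\end{proof}

\end{document}
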